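\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\title{Spaces of curves on arbitrary smooth hypersurfaces: the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be any smooth complex hypersurface of degree $d\ge 3$. We prove that the space of rational curves of each degree on $X$ is irreducible, normal and of the expected dimension if $n\ge 2d-2$, with the known exception of cubic threefolds. For maps of large degree from a curve of positive genus, the same holds if $n\ge 2d$. Both bounds are optimal. The published bounds valid for all curve degrees were exponential in $d$, and a quadratic bound had been announced. We also determine, for all $n$, $d$ and $e$, the largest dimension of the space of degree $e$ maps from $\PP^1$ to a smooth hypersurface of degree $d$ in $\PP^n$. The proofs apply to complete intersections and rest on a sharp bound for the Fujita invariants of subvarieties.
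\end{abstract}

\maketitle

\section{Introduction}

We work over $\mathbb C$. Throughout, $X\subset\PP^n$ is a smooth complete intersection of multidegree $(d_1,\dots,d_c)$ and dimension $N=n-c\ge2$. We put
\[
\iota=n+1-\sum_i d_i,\qquad k=\lfloor N/2\rfloor ,
\]
so that $\omega_X=\cO_X(-\iota)$. Let $C$ be a smooth connected projective curve of genus $g$, and let $\Mor_e(C,X)$ be the scheme of morphisms $f\colon C\to X$ with $\deg f^*\cO_X(1)=e$. Each of its components has dimension at least the \emph{expected dimension}
\[
\mu_e=\iota e+N(1-g).
\]

How large must $n$ be, in terms of $d$, for these spaces to be irreducible of the expected dimension on \emph{every} smooth hypersurface of degree $d$ in $\PP^n$? For rational curves the dimension question is posed, for instance, in the introduction of \cite{BR}. It is a basic case of the problems that make up geometric Manin's conjecture \cite{LT}. We give the exact answer.

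\subsection{Previous results}
For a \emph{general} hypersurface, the spaces of rational curves are irreducible of the expected dimension when $d\le n-2$. This is due to Riedl and Yang \cite{RY}, after Harris, Roth and Starr \cite{HRS}. For general hypersurfaces in the same range, Jovinelly, Lehmann and Riedl \cite{JLR} bounded the Fujita invariants of subvarieties and obtained the expected dimension in higher genus and large degree.

For \emph{arbitrary} smooth hypersurfaces, the following was known.
\begin{itemize}
\item \emph{Small $d$.} Coskun and Starr \cite{CS} treated rational curves on cubics. Lehmann and Tanimoto \cite{LT} obtained the expected dimension on quartics of dimension at least $5$.

\item \emph{Small $e$.} Beheshti and Riedl \cite{BR} proved irreducibility and the expected dimension in genus $0$, even for the Kontsevich compactification, when $d\le (n+e)/(e+1)$. Yu \cite{Yu} recently settled the case $e=1$. He proved that the Fano scheme of lines has the expected dimension for $d\le n$ (the Debarre--de Jong conjecture), and that it is integral and normal for $d\le n-2$.

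\item \emph{All $d$ and unbounded $e$.} Browning and Vishe \cite{BV} used the circle method to prove irreducibility and the expected dimension in genus $0$ when $n$ is exponentially large in $d$. Browning and Sawin \cite{BS} reduced the bound to $n\ge(2d-1)2^{d-1}$. There are further results in exponential ranges by Bilu and Browning \cite{BB}, by Hase-Liu \cite{HL} in higher genus, and by Browning, Vishe and Yamagishi \cite{BVY} for complete intersections. Forthcoming work of Hase-Liu, announced in \cite[\S1]{Mis}, gives a range quadratic in $d$.
\end{itemize}

\subsection{New results}
We abbreviate ``local complete intersection'' to lci. A map $f\colon\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated.

\begin{theorem}\label{thm:hyp}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $d\ge3$, with $n\ge3$.
\begin{enumerate}
\item[(a)] Suppose $n\ge 2d-2$ and $(d,n)\ne(3,4)$. For every $e\ge1$, the scheme $\Mor_e(\PP^1,X)$ is an irreducible normal lci of the expected dimension, and its general member is free.
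\item[(b)] Suppose $n\ge 2d$. For every curve $C$ of genus $g\ge1$ and every $e>2g(n-1)$, the scheme $\Mor_e(C,X)$ is an irreducible normal lci of the expected dimension.
\item[(c)] Both bounds on $n$ are optimal. Let $X$ be the Fermat hypersurface. If $n<2d-2$, then $\dim\Mor_e(\PP^1,X)>\mu_e$ for all $e>k$. If $n<2d$, $g\ge1$ and $e\ge2g$, then $\Mor_e(C,X)$ is reducible or has dimension greater than $\mu_e$.
\end{enumerate}
\end{theorem}

The exception in (a) is necessary: on a cubic threefold, the multiple covers of lines form a second component for $e\ge2$ \cite{CS}. Parts (a) and (b) are special cases of the next theorem.

\begin{theorem}\label{thm:ci}
Let $X$ be a smooth complete intersection and $e\ge1$. Then $\Mor_e(C,X)$ is an irreducible normal lci of dimension $\mu_e$ in each of the following cases:
\begin{enumerate}
\item[(a)] $g=0$, $\iota\ge3$ and $(k+1-\iota)e\le k-2$;
\item[(b)] $g\ge1$, $\iota\ge k+2$ and $e>2gN$.
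\end{enumerate}
In case \textup{(a)} the general member is free. The hypothesis of \textup{(a)} holds for all $e\ge1$ if $\iota\ge3$ and $\iota>N/2$.
\end{theorem}

For the dimension alone we obtain a complete answer, with no restriction on the degrees.

\begin{theorem}\label{thm:dim}
For every smooth complete intersection $X$ and every $e\ge1$,
\[
\dim\Mor_e(\PP^1,X)\le\max\{\iota e+N,\ (k+1)e+N-k\}.
\]
Equality holds for the Fermat hypersurface, for all $n\ge3$, $d\ge2$ and $e\ge1$. In particular, $\Mor_e(\PP^1,X)$ has the expected dimension for every smooth hypersurface of degree $d$ in $\PP^n$ if and only if
\[
d\le n-k+\frac ke,\qquad\text{where } k=\Bigl\lfloor\frac{n-1}2\Bigr\rfloor .
\]
\end{theorem}

For $n\ge7$, the excess families on the Fermat hypersurface consist generically of embeddings. So in that range the same inequality answers the question as phrased in \cite{BR}, for smooth rational curves.

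For $e=1$ and $c=1$, Theorems~\ref{thm:ci}(a) and~\ref{thm:dim} recover Yu's results, which were proved by a different method. For $e=1$ and arbitrary $c$, Theorem~\ref{thm:dim} shows that the Fano scheme of lines on every smooth Fano complete intersection has the expected dimension, as conjectured by Canning \cite{Can}.

All of these statements follow from a theorem on adjoint bundles. For $0\le j\le N$ set
\[
a_j=\max\bigl\{\iota-j,\ \min(j,N-j)+1\bigr\}\ \ge 1 .
\]

\begin{theorem}\label{thm:adj}
Let $Y$ be a smooth connected projective variety of dimension $N-j$, and let $\varphi\colon Y\to X$ be a morphism that is generically finite onto its image. Then
\[
H^0\bigl(Y,\omega_Y\otimes\varphi^*\cO_X(a_j)\bigr)\ne0 .
\]
\end{theorem}

Let $H$ be the hyperplane class. The Fujita invariant $a(Z,H)$ of a positive-dimensional subvariety $Z\subset X$ is the least $t$ such that $K_Y+tH$ is pseudo-effective on a resolution $Y$ of $Z$. Theorem~\ref{thm:adj} gives $a(Z,H)\le a_j$ when $Z$ has codimension $j$. On the Fermat hypersurface this is sharp for every $1\le j\le N-1$. In particular, if $\iota>N/2$, no subvariety has larger Fujita invariant than $X$. If $\iota\ge k+2$, every proper subvariety has strictly smaller Fujita invariant.

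Our proofs use Kawamata--Viehweg vanishing. Unlike the circle method, they do not apply in a fixed positive characteristic.

\subsection{The method}
We start from the idea that Beheshti and Mukhopadhyay \cite[\S4]{BM}, following \cite{B06}, use to bound families of highly tangent lines. If deformations of a smooth variety $S\to X$ sweep out a variety of dimension $m$, wedging them gives a nonzero section of $\bigwedge^mT_X|_S\otimes\omega_S$. (A version with contact conditions is used in \cite{BM}.) One then rules out this section using the Euler sequence, the partial derivatives of the equation, and the cohomology of line bundles on $S$. In \cite{BM}, $S$ resolves a two-dimensional cone, and its cohomology is controlled by Castelnuovo's bound for the base curve.

We take $S$ to be a resolution of the whole swept variety. The new point is Lemma~\ref{lem:acm}: if an adjoint bundle on $S$ has no sections, then a range of intermediate cohomology vanishes for \emph{all} twists. This replaces Castelnuovo's bound and requires no information about the degree or singularities of the swept variety. It yields Theorem~\ref{thm:adj} in Section~\ref{sec:adj}.

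Section~\ref{sec:fam} deduces dimension bounds. The principle that Fujita invariants control families of curves is due to Lehmann and Tanimoto \cite{LT}, and was developed in higher genus in \cite{LRT,JLR}; we prove the explicit form we need. Section~\ref{sec:irr} proves irreducibility by showing that a natural compactification is connected and normal. Section~\ref{sec:sharp} gives the examples.

\subsection{Standard tools}
Besides resolution of singularities, Bertini's theorem and generic smoothness, we use three facts.
\begin{enumerate}
\item[(KV)] If $L$ is a nef and big line bundle on a smooth projective variety $Y$, then $H^i(Y,\omega_Y\otimes L)=0$ for $i>0$ \cite[Theorem 4.3.1]{Laz}.
\item[(Def)] The tangent space of $\Mor_e(C,X)$ at $f$ is $H^0(C,f^*T_X)$, and every component has dimension at least $\mu_e$. If $H^1(C,f^*T_X)=0$, the scheme is smooth of dimension $\mu_e$ at $f$ \cite[II.1]{Kol}.
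\item[(Con)] A closed subset of $\PP^r$ defined by at most $r-1$ forms of positive degree is nonempty and connected \cite[\S3.3]{Laz}.
\end{enumerate}

\section{Adjoint bundles on subvarieties}\label{sec:adj}

In this section $Y$ is a smooth connected projective variety of dimension $m$, and $\varphi\colon Y\to\PP^n$ is generically finite onto its image. Write $\mathcal F(t)=\mathcal F\otimes\varphi^*\cO(t)$. The line bundle $\cO_Y(1)$ is globally generated and big, so (KV) gives
\begin{equation}\label{eq:kv}
H^i(Y,\omega_Y(t))=0\qquad(i\ge1,\ t\ge1).
\end{equation}
Multiplication by a nonzero section of $\cO_Y(1)$ shows that $h^0(Y,\omega_Y(t))$ is nondecreasing in $t$.

\begin{lemma}\label{lem:top}
$H^0(Y,\omega_Y(m+1))\ne0$.
\end{lemma}

\begin{proof}
This is well known. The polynomial $\chi(\omega_Y(t))$ has degree exactly $m$, so it is nonzero for some $t\in\{1,\dots,m+1\}$. By \eqref{eq:kv}, its value there is $h^0(\omega_Y(t))$.
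\end{proof}

\begin{lemma}\label{lem:acm}
Let $j\ge0$ and suppose that $H^0(Y,\omega_Y(j+1))=0$. Then
\[
H^i(Y,\omega_Y(t))=0\qquad\text{for all } 1\le i\le j \text{ and all } t\in\mathbb Z .
\]
\end{lemma}

\begin{proof}
We use induction on $j$, for all $(Y,\varphi)$ at once. For $j=0$ there is nothing to prove. Let $j\ge1$. By Lemma~\ref{lem:top}, $m\ge j+1\ge2$.

Let $Y'\subset Y$ be the preimage of a general hyperplane. It is smooth by Bertini's theorem. It is connected, because $H^1(Y,\cO_Y(-1))$ is dual to $H^{m-1}(Y,\omega_Y(1))=0$. The top self-intersection of $\cO_{Y'}(1)$ is positive, so $\varphi|_{Y'}$ is generically finite onto its image. Adjunction gives exact sequences
\begin{equation}\label{eq:adjunction}
0\to\omega_Y(t)\to\omega_Y(t+1)\to\omega_{Y'}(t)\to0 .
\end{equation}

Take $t=j$. We have $H^0(\omega_Y(j+1))=0$ by hypothesis and $H^1(\omega_Y(j))=0$ by \eqref{eq:kv}. Hence $H^0(Y',\omega_{Y'}(j))=0$, and so $H^0(Y',\omega_{Y'}(t))=0$ for all $t\le j$. By induction, $H^i(Y',\omega_{Y'}(t))=0$ for $1\le i\le j-1$ and all $t$. Together these give
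\[
H^{i-1}(Y',\omega_{Y'}(t))=0\qquad(1\le i\le j,\ t\le0).
\]
For such $i$ and $t$, the sequences \eqref{eq:adjunction} yield injections
\[
H^i(\omega_Y(t))\hookrightarrow H^i(\omega_Y(t+1))\hookrightarrow\cdots\hookrightarrow H^i(\omega_Y(1))=0 .
\]
The case $t\ge1$ is \eqref{eq:kv}.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
Suppose that $\varphi(Y)\subset X$, and put $j=N-m$. If $H^0(Y,\omega_Y(j+1))=0$, then $H^0(Y,\omega_Y(\iota-j))\neq0$.
\end{proposition}

\begin{proof}
The differential $T_Y\to\varphi^*T_X$ is generically injective. Its $m$-th exterior power is therefore a nonzero section of $\varphi^*\bigwedge^mT_X\otimes\omega_Y$. Since $\bigwedge^mT_X\cong\Omega_X^j\otimes\omega_X^{-1}$, we obtain
\begin{equation}\label{eq:section}
H^0\bigl(Y,\varphi^*\Omega_X^j\otimes\omega_Y(\iota)\bigr)\ne0 .
\end{equation}

Because $X$ is smooth, the conormal and Euler sequences give inclusions of subbundles
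\[
A:=\bigoplus_{i=1}^c\cO_X(-d_i)\ \subset\ \Omega_{\PP^n}|_X\ \subset\ B:=\cO_X(-1)^{\oplus(n+1)} .
\]
Thus $P=B/A$ is a vector bundle containing $\Omega_X$ as a subbundle, and $\Omega_X^j$ is a subbundle of $\bigwedge^jP$. By \eqref{eq:section}, the bundle
\[
G=\varphi^*\textstyle\bigwedge^jP\otimes\omega_Y(\iota)
\]
has a nonzero section.

The sequence $0\to A\to B\to P\to0$ gives the exact Koszul complex
\[
0\to\Sym^jA\to\Sym^{j-1}A\otimes B\to\cdots\to A\otimes\textstyle\bigwedge^{j-1}B\to\bigwedge^jB\to\bigwedge^jP\to0 .
\]
All its terms are vector bundles, so it stays exact after pulling back to $Y$ and tensoring with $\omega_Y(\iota)$. We obtain a resolution
\[
0\to K_j\to\cdots\to K_1\to K_0\to G\to0 .
\]
Each $K_i$ is a direct sum of line bundles of the form $\omega_Y(t)$, and $K_0$ is a direct sum of copies of $\omega_Y(\iota-j)$.

By Lemma~\ref{lem:acm}, $H^i(K_i)=0$ for $1\le i\le j$. Let $I_i$ be the image of $K_i\to K_{i-1}$, and put $I_{j+1}=0$. The sequences $0\to I_{i+1}\to K_i\to I_i\to0$ give injections
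\[
H^1(I_1)\hookrightarrow H^2(I_2)\hookrightarrow\cdots\hookrightarrow H^{j+1}(I_{j+1})=0 .
\]
Hence $H^0(K_0)\to H^0(G)$ is surjective. As $H^0(G)\neq0$, we conclude that $H^0(\omega_Y(\iota-j))\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adj}]
If $j\ge N/2$, then $a_j\ge N-j+1=\dim Y+1$, and Lemma~\ref{lem:top} applies. If $j<N/2$, then $a_j=\max\{\iota-j,j+1\}$, and Proposition~\ref{prop:dichotomy} applies.
\end{proof}

\section{Dimensions of families of maps}\label{sec:fam}

Fix $e\ge1$. Let $M\subset\Mor_e(C,X)$ be an irreducible locally closed subset, with its reduced structure. Let $\Gamma_M$ be the closure of the image of
\[
C\times M\to C\times X,\qquad (p,f)\mapsto(p,f(p)).
\]
Write $j(M)$ for the codimension of $\Gamma_M$ in $C\times X$, so that $0\le j(M)\le N$.

\begin{proposition}\label{prop:family}
If $j=j(M)$, then $\dim M\le a_je+N-j$.
\end{proposition}

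\begin{proof}
Put $a=a_j$ and $m=N-j$. Let $\cY\to\Gamma_M$ be a projective resolution of singularities, with projections $\pi\colon\cY\to C$ and $\varphi\colon\cY\to X$. We may replace $M$ by a dense open subset, and we assume that $M$ is smooth.

\smallskip
\emph{Step 1: lifting the family.}
The dominant map $C\times M\to\Gamma_M$ lifts to a rational map to $\cY$. Its indeterminacy locus has codimension at least $2$, so it does not dominate $M$. After shrinking $M$, we have a dominant morphism
\[
\sigma\colon C\times M\to\cY
\]
over $C$. Each $f\in M$ gives a section $\sigma(\cdot,f)$ of $\pi$.

Since $\cY$ is irreducible and $\pi$ has a section, the Stein factorization shows that $\pi$ has connected fibres. A general fibre $Y$ is therefore smooth and connected of dimension $m$, and $\varphi$ maps it birationally onto its image. By Theorem~\ref{thm:adj}, the line bundle
\[
L=\omega_{\cY}\otimes\pi^*\omega_C^{-1}\otimes\varphi^*\cO_X(a)
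\]
has a nonzero section on $Y$. By generic base change, $E=\pi_*L$ is nonzero. So $\pi^*E\to L$ is surjective on a dense open subset $W\subset\cY$.

Choose $(p,f)\in C\times M$ such that $\sigma(p,f)\in W$ and $d\sigma$ is surjective at $(p,f)$. Put $s=\sigma(\cdot,f)$.

\smallskip
\emph{Step 2: $\deg s^*L\ge0$.}
This is the usual deduction of semipositivity from vanishing. Since $s(p)\in W$, pulling back $\pi^*E\to L$ by $s$ gives a nonzero map $E\to s^*L$. Suppose that $\deg s^*L<0$, so that $R=(s^*L)^{-1}$ is ample on $C$.

As $a\ge1$, the line bundle $\varphi^*\cO_X(a)\otimes\pi^*R$ is the pullback of an ample line bundle on $\Gamma_M$ by a birational morphism. It is therefore nef and big. The Leray spectral sequence and (KV) give
\[
H^1(C,E\otimes\omega_C\otimes R)\ \subset\ H^1\bigl(\cY,\omega_\cY\otimes\varphi^*\cO_X(a)\otimes\pi^*R\bigr)=0 .
\]
On the other hand, the map $E\otimes\omega_C\otimes R\to\omega_C$ is generically surjective, so it induces a surjection on $H^1$. This contradicts $H^1(C,\omega_C)\ne0$.

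\smallskip
\emph{Step 3: counting deformations.}
The morphism $\pi$ is smooth along $s(C)$, since $d\pi\circ ds$ is the identity. Hence $T=s^*T_{\cY/C}$ is a vector bundle of rank $m$. By Step 2,
\[
\deg T=ae-\deg s^*L\le ae .
\]
Differentiating $\sigma$ gives a linear map $T_fM\to H^0(C,T)$. Its composite with $d\varphi$ is the inclusion $T_fM\subset H^0(C,f^*T_X)$, so it is injective. Its image spans the fibre of $T$ at $p$, because $d\sigma$ is surjective at $(p,f)$. Thus there is an injection $\cO_C^{\oplus m}\to T$, whose cokernel has length $\deg T$. Therefore
\[
\dim M\le h^0(C,T)\le m+\deg T\le m+ae .\qedhere
\]
\end{proof}

Define
\[
\lambda_e=(k+1)e+N-k,\qquad \beta_e=\max\{(\iota-1)e+N-1,\ \lambda_e\}.
\]

\begin{corollary}\label{cor:bound}
We always have $\dim M\le\max\{\iota e+N,\lambda_e\}$. If $j(M)\ge1$, then $\dim M\le\beta_e$.
\end{corollary}

\begin{proof}
The quantity $(\iota-j)e+N-j$ decreases with $j$. By Proposition~\ref{prop:family}, it suffices to check that
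\[
(\min(j,N-j)+1)e+N-j\le\lambda_e\qquad(0\le j\le N).
\]
For $j\le k$, the left side is $(e-1)j+e+N$. This is nondecreasing in $j$ and equals $\lambda_e$ at $j=k$. For $j>k$ we have $N-j\le k$ and $N-j\le N-k$, and the inequality follows.
\end{proof}

This proves the upper bound in Theorem~\ref{thm:dim}.

Next we bound the locus where $\Mor_e(C,X)$ may be singular. Define a closed subset $\Sigma_e\subset\Mor_e(C,X)$ by
\[
\Sigma_e=\begin{cases}
\{f: H^1(\PP^1,f^*T_X\otimes\cO_{\PP^1}(-1))\ne0\}&\text{if } g=0,\\
\{f: H^1(C,f^*T_X)\ne0\}&\text{if } g\ge1.
\end{cases}
\]
For $g=0$ this is the locus of non-free maps. In every genus, (Def) shows that $\Mor_e(C,X)$ is smooth of dimension $\mu_e$ outside $\Sigma_e$.

\begin{proposition}\label{prop:bad}
$\dim\Sigma_e\le\beta_e+gN$.
\end{proposition}

\begin{proof}
Let $D=p_1+\dots+p_g$ be a sum of $g$ general points of $C$, with $D=0$ if $g=0$. Then $H^1(C,\cO_C(D))=0$.

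We claim that for $f\in\Sigma_e$, the global sections of $f^*T_X\otimes\cO_C(-D)$ do not generate this bundle at any point. Otherwise there would be a generically surjective map $\cO_C(D)^{\oplus N}\to f^*T_X$. Such a map is surjective on $H^1$, also after any twist. This would give $H^1(f^*T_X)=0$, and for $g=0$ also $H^1(f^*T_X\otimes\cO_{\PP^1}(-1))=0$. The claim follows.

Let $M$ be an irreducible component of $\Sigma_e$. Let $M'$ be a reduced irreducible component of a nonempty fibre of
\[
M\to X^g,\qquad f\mapsto(f(p_1),\dots,f(p_g)).
\]
Then $\dim M'\ge\dim M-gN$, and for every $f\in M'$ we have
\[
T_fM'\subset H^0\bigl(C,f^*T_X\otimes\cO_C(-D)\bigr).
\]

Suppose $j(M')=0$. By generic smoothness there is a point $(p,f)\in(C\setminus D)\times M'$ at which evaluation $T_fM'\to T_{f(p)}X$ is surjective. This contradicts the claim. So $j(M')\ge1$, and Corollary~\ref{cor:bound} gives $\dim M'\le\beta_e$.
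\end{proof}

\section{Irreducibility and normality}\label{sec:irr}

\begin{proposition}\label{prop:criterion}
Let $e\ge\max\{1,2g-1\}$. Assume that
\begin{enumerate}
\item[(i)] $\dim\Sigma_e\le\mu_e-2$;
\item[(ii)] $\dim\Mor_{e'}(C,X)+e-e'\le\mu_e-2$ for all $0\le e'<e$.
\end{enumerate}
Then $\Mor_e(C,X)$ is a nonempty irreducible normal lci of dimension $\mu_e$.
\end{proposition}

\begin{proof}
We compactify by allowing base points. Let $J=\Pic^e(C)$, and let $\mathcal L$ be a Poincar\'e bundle on $C\times J$. Since $e\ge2g-1$, for each $r\ge1$ the direct image $V_r$ of $\mathcal L^{\otimes r}$ on $J$ is locally free of rank $re+1-g$, and its formation commutes with base change.

Let $\rho\colon\mathbf P\to J$ be the bundle of lines in $V_1^{\oplus(n+1)}$. A point of $\mathbf P$ is a line bundle of degree $e$ with a nonzero tuple of sections $(u_0,\dots,u_n)$, up to scaling. The variety $\mathbf P$ is smooth and projective, of dimension $g+(n+1)(e+1-g)-1$.

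Substituting the tuple into the equations of $X$ defines a section of the vector bundle
\[
\bigoplus_{i=1}^c\cO_{\mathbf P}(d_i)\otimes\rho^*V_{d_i},
\qquad\text{of rank}\quad \sum_{i=1}^c(d_ie+1-g)=\dim\mathbf P-\mu_e .
\]
Let $Q$ be its zero scheme. Every component of $Q$ has dimension at least $\mu_e$. By the universal property of $\PP^n$, the open subscheme of $Q$ where the $u_i$ have no common zero is $\Mor_e(C,X)$.

\smallskip
\emph{$Q$ is nonempty and connected.}
Since $\Mor_0(C,X)=X$, condition (ii) for $e'=0$ gives $\mu_e\ge N+e+2>g$. Each fibre of $Q\to J$ lies in a projective space whose dimension exceeds the number of defining forms by $\mu_e-g\ge1$. By (Con), all fibres are nonempty and connected. As $Q\to J$ is proper and $J$ is connected, $Q$ is connected.

\smallskip
\emph{$Q$ is a normal lci.}
Consider a tuple in $Q$ whose base divisor has degree $b\ge1$. Removing the base divisor gives a morphism $C\to X$ of degree $e-b$. Thus the boundary $\partial Q=Q\setminus\Mor_e(C,X)$ is covered by the images of the natural morphisms
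\[
\Sym^bC\times\Mor_{e-b}(C,X)\to Q,\qquad 1\le b\le e .
\]
By (i) and (ii), the closed set $\partial Q\cup\Sigma_e$ has dimension at most $\mu_e-2$. In particular it contains no component of $Q$. Outside this set, $Q$ is smooth of dimension $\mu_e$.

It follows that $Q$ has pure dimension $\mu_e$. Its codimension in $\mathbf P$ equals the number of local equations, so it is an lci and hence Cohen--Macaulay. It is also regular in codimension one. By Serre's criterion, $Q$ is normal.

\smallskip
A connected normal noetherian scheme is irreducible. So $Q$ is irreducible, and so is its dense open subscheme $\Mor_e(C,X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
We check the hypotheses of Proposition~\ref{prop:criterion}.

\smallskip
(a) Here $g=0$ and $\mu_e=\iota e+N$. We have
\[
\mu_e-\bigl((\iota-1)e+N-1\bigr)=e+1\ge2,\qquad
\mu_e-\lambda_e=(\iota-k-1)e+k\ge2 .
\]
So $\beta_e\le\mu_e-2$, and Proposition~\ref{prop:bad} gives (i).

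The affine function $e'\mapsto(\iota-k-1)e'+k$ is nonnegative at $0$ and at $e$, hence between them. By Corollary~\ref{cor:bound}, $\dim\Mor_{e'}(\PP^1,X)\le\mu_{e'}$ for $1\le e'<e$. This also holds for $e'=0$. Since $\iota\ge3$,
\[
\mu_{e'}+e-e'=\mu_e-(\iota-1)(e-e')\le\mu_e-2,
\]
which gives (ii). The general member is free by (i).

Finally, suppose $\iota\ge3$ and $\iota>N/2$. Then $\iota\ge k+1$, so $(\iota-k-1)e+k\ge\iota-1\ge2$ for every $e\ge1$.

\smallskip
(b) Since $k\ge1$ and $\iota\ge k+2$, we have $\iota\ge3$ and $\beta_{e'}=(\iota-1)e'+N-1$ for every $e'\ge1$. Put
\[
\gamma_{e'}=(\iota-1)e'+(g+1)N-1 .
\]
By Proposition~\ref{prop:bad}, $\dim\Sigma_{e'}\le\gamma_{e'}$ for $e'\ge1$. As $\mu_e-\gamma_e=e-2gN+1\ge2$, condition (i) holds.

For $e'\ge1$ we have $\dim\Mor_{e'}(C,X)\le\max\{\mu_{e'},\gamma_{e'}\}$. This also holds for $e'=0$, since $N\le\gamma_0$. For $0\le e'<e$,
\[
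\mu_{e'}+e-e'=\mu_e-(\iota-1)(e-e')\le\mu_e-2,\qquad
\gamma_{e'}+e-e'\le\gamma_e\le\mu_e-2 .
\]
This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\textup{(a)} and \textup{(b)}]
For a hypersurface, $N=n-1$ and $\iota=n+1-d$. Therefore
\begin{equation}\label{eq:translate}
\iota\ge k+1\iff n\ge2d-2,\qquad\qquad \iota\ge k+2\iff n\ge2d .
\end{equation}
If $d\ge3$ and $n\ge2d-2$, then $\iota\ge3$ unless $(d,n)=(3,4)$. Now apply Theorem~\ref{thm:ci}.
\end{proof}

\section{Sharpness}\label{sec:sharp}

Let $X=\{x_0^d+\dots+x_n^d=0\}$ with $d\ge2$ and $n\ge3$, so that $N=n-1$. We use the classical linear subspaces of $X$. Fix $\zeta$ with $\zeta^d=-1$. For $1\le j\le k$, put
\[
Z_j=X\cap\{x_1=\zeta x_0,\ x_3=\zeta x_2,\ \dots,\ x_{2j-1}=\zeta x_{2j-2}\}.
\]
This is a cone with vertex $\PP^{j-1}$ over the Fermat hypersurface $X_j$ in the variables $x_{2j},\dots,x_n$, which has dimension $N-2j\ge0$. So $Z_j$ has dimension $N-j$. It is the union of a family of $j$-planes parametrized by $X_j$, any two of which meet exactly in the vertex. In particular, $X$ contains at least two $k$-planes.

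\begin{proof}[End of the proof of Theorem~\ref{thm:dim}]
Since $X$ contains a line, $\Mor_e(\PP^1,X)$ is nonempty. By (Def), its dimension is at least $\iota e+N$.

For each $k$-plane in the ruling of $Z_k$, the degree $e$ maps to that plane whose image is not in the vertex form a family of dimension $(k+1)e+k$. These families are pairwise disjoint and are parametrized by $X_k$. Their union has dimension
\[
(k+1)e+k+(N-2k)=\lambda_e .
\]
Hence the upper bound is attained. If $k\ge3$, a general map in these families is an embedding.

It follows that the dimension is the expected one for all smooth hypersurfaces of degree $d$ exactly when $\lambda_e\le\iota e+N$. This inequality is equivalent to $d\le n-k+k/e$. (It implies $d\le n$, so every such hypersurface contains a line and the spaces are nonempty.)
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\textup{(c)}]
If $n<2d-2$, then $\iota\le k$ by \eqref{eq:translate}. For $g=0$ and $e>k$ we get
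\[
\lambda_e-\mu_e=(k+1-\iota)e-k>0 .
\]

Now let $n<2d$, so that $\iota\le k+1$, and let $g\ge1$ and $e\ge2g$. Every line bundle of degree $e$ on $C$ is globally generated, so $C$ has a map of degree $e$ to $\PP^1$. Let $\Lambda\ne\Lambda'$ be $k$-planes in $X$. Then $\Mor_e(C,\Lambda)$ is a nonempty closed subset of $\Mor_e(C,X)$. By (Def) for $\PP^k$, its dimension is at least
\[
(k+1)e+k(1-g)\ \ge\ \iota e+N(1-g)=\mu_e .
\]
It is a proper subset, since $C$ also maps with degree $e$ onto a line of $\Lambda'$ not contained in $\Lambda$. So $\Mor_e(C,X)$ cannot be irreducible of dimension $\mu_e$.
\end{proof}

Finally, the bound $a(Z,H)\le a_j$ is attained on $X$ for each $1\le j\le N-1$. A smooth linear section of codimension $j$ has Fujita invariant $\iota-j$. If $j\le k$, each component of $Z_j$ is resolved by a $\PP^j$-bundle on whose fibres $H$ is the hyperplane class, so its Fujita invariant is at least $j+1$. If $j>k$, then $X$ contains a linear space of dimension $N-j$, whose Fujita invariant is $N-j+1$.

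\end{document}
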